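\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{asmp}[theorem]{Assumption}

\def\d{{\mathrm d}}
\def\E{{\mathbb E}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\PP{{\mathcal P}}
\def\G{{\mathcal G}}
\def\F{{\mathcal F}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\M{{\mathcal M}}
\def\W{{\mathcal W}}
\def\one{{\mathbf 1}}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\osc}{osc}
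\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title[Ergodicity under arbitrarily weak common noise]{Ergodicity of flows of conditional measures under arbitrarily weak common noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Prompted by the question of whether common noise can remove the phase transitions of mean-field systems, this paper proves that two common Brownian motions of arbitrarily small intensity do so for every smooth McKean--Vlasov diffusion on the torus, in every dimension. Under a H\"ormander-type condition on the common noise alone, the flow of conditional laws has a compact transition semigroup, a unique invariant measure and a spectral gap. No convexity, monotonicity, gradient structure or smallness is required of the interaction. Moreover, propagation of chaos holds uniformly in time at the optimal weak rate $1/N$, and the $N$-particle system converges in total variation at an exponential rate independent of $N$. The main ingredient is a H\"ormander theorem on the space of measures.

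An application to long-run average rewards under partial observation is included.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Flows of conditional measures}
In a mean-field system with common noise, the state of the population is the conditional law $\mu_t=\Law(X_t|\G_t)$ of one particle given that noise. It\^o's formula for such flows, proved for diffusions in \cite{CD} and for semimartingales by Guo and Zhang \cite{GZ}, identifies the generator of this measure-valued process. The generator is a very degenerate second-order operator. The state space has infinite dimension, while $n$ common Brownian motions diffuse in only $n$ directions.

A basic question is whether so little noise can restore the uniqueness that mean-field models lose through interaction. Without common noise, a McKean--Vlasov equation may have several stationary states \cite{CGPS,Da}. The particle system then relaxes more and more slowly as $N$ grows, and propagation of chaos may fail to be uniform in time; see \cite{DGPS}. To our knowledge, the existing results in which noise restores a unique invariant measure need a special interaction, a strong noise, or infinitely many noises.

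\subsection*{Our work}
We show that on the torus none of these is needed. Consider
\begin{equation}\label{mkv}
\d X_t=b(X_t,\mu_t)\,\d t+\d B_t+\sum_{j=1}^n\sigma_j(X_t)\circ\d W^j_t,\qquad \mu_t=\Law(X_t|\G_t),
\end{equation}
where $(\G_t)$ is the filtration of $W$. Suppose that the Lie algebra generated by $\sigma_1,\dots,\sigma_n$ approximates every gradient field. This condition does not involve $b$, it is unchanged when the $\sigma_j$ are multiplied by any $\varepsilon\ne0$, and in each dimension it is met by two explicit fields. Then, for \emph{every} smooth drift $b$:
\begin{itemize}
\item the transition semigroup of $(\mu_t)$ is compact on Lipschitz functions and has a spectral gap, so that there is exactly one invariant measure (Theorem \ref{thm:erg});
\item the law of the empirical measure of $N$ particles is within $O(1/N)$ of the law of $\mu_t$ on smooth test functions, uniformly in $t\ge0$ (Theorem \ref{thm:part}(i));
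\item the joint law of all $N$ particles is within $C\sqrt N e^{-ct}$ of equilibrium in total variation, with $C$ and $c$ independent of $N$ (Theorem \ref{thm:part}(ii)).
\end{itemize}
In particular, the mixing time is $O(\log N)$, however many stable phases the system has in the absence of common noise.

The analysis rests on two components. The first is a H\"ormander theorem: every infinitesimal change of $\mu_T$ can be reproduced, up to an arbitrarily small error, by a variation of the common noise (Theorem \ref{thm:hor}). The second is a coupling which makes two particle systems coalesce once their empirical measures are within $O(N^{-1/2})$, at an entropy cost bounded in $N$ (Proposition \ref{prop:passive}).

\subsection*{Related works}
The closest works are those of Maillet \cite{Ma}, Delarue, Tanr\'e and Maillet \cite{DTM}, and Bao and Wang \cite{BW}, on additive common noise in Euclidean space. They obtain a unique invariant measure under structural conditions on the drift and the intensities. In \cite{DTM}, for example, particles are attracted to their conditional mean and the idiosyncratic noise is small. Our setting differs from theirs and does not contain it: for additive noise, a theorem covering all interactions would be false (Remark \ref{rmk:scope}). Infinite-dimensional noises are used in \cite{ABKO,DH}. Another mechanism is stabilization by strong incompressible transport noise, as in \cite{FGL}; to our recollection, Gess, Gvalani and Martini have applied it to the invariant measures of McKean--Vlasov equations. Without common noise, Delarue and Tse \cite{DT} obtain the time-uniform rate $1/N$ from stability of the limit equation, and we follow them in deducing it from decay of the derivatives of the limit semigroup.

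The strategy of compensating a change of initial condition by a variation of the noise, and of deducing a spectral gap from the resulting gradient bound, is due to Hairer and Mattingly \cite{HM,HM2}. Kuksin, Nersesyan and Shirikyan \cite{KNS} showed, for bounded noises, that on a compact state space a qualitative density property is enough. Our bracket induction is a forward-in-time form of Bismut's argument \cite{Bi}, and the approximation of flows by brackets is classical in geometric control; see \cite{AS}. For the particle system we use reflection coupling \cite{Eb,LR}, generalized couplings \cite{BKS}, and the distance-like function of the weak Harris theorem \cite{HMS}.

\subsection*{Notation}
\begin{itemize}
\item $\T^d=\R^d/(2\pi\Z)^d$, and $\PP$ is the set of probability measures on $\T^d$. The pairing of a distribution and a function is $\langle\rho,\varphi\rangle$.
\item $H^k$ is the Sobolev space with norm $\|\rho\|_k^2=\sum_{\xi\in\Z^d}(1+|\xi|^2)^k|\hat\rho(\xi)|^2$. We fix an integer $s>d/2+3$ and write
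\[
H=H^{-s},\qquad \|\cdot\|=\|\cdot\|_{-s},\qquad H_0=\{\rho\in H:\langle\rho,1\rangle=0\}.
\]
The set $\PP$ is bounded in $H^{-s+3}$ and compact in $H^{-s+2}$. It carries the metric $\|\mu-\nu\|$, which induces weak convergence and is bounded by a multiple of the Wasserstein-$1$ distance. Multiplication by an element of $H^{s+1}$ is bounded on $H^k$ for $|k|\le s+1$.
\item For $\Phi:\PP\to\R$, $\osc\Phi=\sup\Phi-\inf\Phi$, and $[\Phi]_1$ is the Lipschitz constant. The space $\Lip(\PP)$ has norm $\sup|\Phi|+[\Phi]_1$. The Kantorovich distance between laws on $\PP$ is $\W$.
\item For a vector field $v$, $S_v\rho=-\Div(v\rho)$, and $S_j=S_{\sigma_j}$. With $[w,v]=w\cdot\nabla v-v\cdot\nabla w$, one has $S_vS_w-S_wS_v=S_{[w,v]}$.
\item For $x\in(\T^d)^N$, $m(x)=\frac1N\sum_i\delta_{x_i}$. Total variation distance is the supremum over events.
\item Constants $C,c>0$ may change from line to line. They never depend on $N$ or on initial conditions.
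\end{itemize}

\section{Assumptions and main results}

Let $W$ be an $n$-dimensional Brownian motion with completed filtration $(\G_t)_{t\geq0}$, and put $\G=\G_\infty$. Let $B,B^1,B^2,\dots$ be $d$-dimensional Brownian motions. These processes and the initial positions are independent. We study \eqref{mkv} with $X_0\sim\mu$, together with the particle system $\mathbf X=(X^1,\dots,X^N)$,
\begin{equation}\label{part}
\d X^i_t=b\big(X^i_t,m(\mathbf X_t)\big)\,\d t+\d B^i_t+\sum_{j=1}^n\sigma_j(X^i_t)\circ\d W^j_t .
\end{equation}
Any other positive intensity of the idiosyncratic noise reduces to this one by a time change.

\subsection{Assumptions and preliminary tools}
The drift is only required to be smooth. Write $b(\mu)=b(\cdot,\mu)$.

\begin{asmp}[Smoothness]\label{asp:b}
The map $b$ takes $\PP$ into $H^{s+1}(\T^d;\R^d)$. There is a Lipschitz map $Db$ from $\PP$ to the bounded linear operators $H^{-s-1}\to H^{s+1}(\T^d;\R^d)$ such that
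\[
b(\nu)-b(\mu)=\int_0^1Db\big(\mu+\tau(\nu-\mu)\big)(\nu-\mu)\,\d\tau .
\]
\end{asmp}

This holds for $b(x,\mu)=\int K(x,y)\mu(\d y)$ and for $b(x,\mu)=F(x,\langle\mu,g_1\rangle,\dots,\langle\mu,g_k\rangle)$, with arbitrary smooth $K,F,g_i$. Next comes the condition on the noise.

\begin{asmp}[Bracket condition]\label{asp:h}
The fields $\sigma_1,\dots,\sigma_n$ are smooth. The closure, in the uniform norm, of the Lie algebra $\mathfrak g$ that they generate contains $\nabla\varphi$ for every $\varphi\in C^\infty(\T^d)$.
\end{asmp}

\begin{lemma}[Two noises suffice]\label{lem:two}
Let $\omega\in\R^d$ have rationally independent coordinates, and let $\psi(x)=\prod_{i=1}^d(2-\cos x_i)^{-1}$. For every $\varepsilon\neq0$, the fields $\sigma_1=\varepsilon\omega$ and $\sigma_2=\varepsilon\nabla\psi$ satisfy Assumption \ref{asp:h}.
\end{lemma}

\begin{proof}
The algebra $\mathfrak g$ contains $\nabla(\omega\cdot\nabla)^k\psi$ for all $k\ge0$. Let a vector measure $\lambda$ annihilate these fields, and put $\Theta(y)=\int\nabla\psi(x+y)\cdot\lambda(\d x)$. The analytic function $\tau\mapsto\Theta(\tau\omega)$ vanishes to infinite order at $0$, hence identically. The line $\R\omega$ is dense in $\T^d$, so $\Theta=0$. The Fourier coefficients of $\psi$ are proportional to $(2-\sqrt3)^{|\xi_1|+\dots+|\xi_d|}$ and do not vanish. Therefore $\lambda$ annihilates every $\nabla e^{i\xi\cdot x}$, and the Hahn--Banach theorem gives the claim.
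\end{proof}

Both assumptions are in force from now on. The coefficients are Lipschitz, so \eqref{mkv} and \eqref{part} have unique strong solutions \cite{CD,KX}, and $\mu_t=\Law(X_t|\G)$ is weakly continuous in $t$. Conditioning on $\G$ cancels It\^o integrals against Brownian motions independent of $W$ and commutes with those against $W$ \cite[Lemma B.1]{LSZ}. This gives It\^o's formula for linear functionals of $\mu_t$ (compare \cite[Section 3.1]{GZ}):
\begin{equation}\label{spde}
\d\mu_t=\big(\A\mu_t+\B(\mu_t)\big)\d t+\sum_jS_j\mu_t\,\d W^j_t,
\end{equation}
where
\[
\A=\tfrac12\Delta+\tfrac12\sum_jS_j^2,\qquad \B(\mu)=-\Div\big(b(\mu)\mu\big).
\]
The empirical measure $m(\mathbf X_t)$ satisfies \eqref{spde} with the extra term
\begin{equation}\label{MN}
\d M^N_t=-\frac1N\sum_i\Div\big(\delta_{X^i_t}\,\d B^i_t\big),\qquad \d[M^N]_t\le \frac CN\,\d t,
\end{equation}
where $[\,\cdot\,]$ is the scalar quadratic variation in $H$.

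The derivative of $\B$ is $L_\mu\rho=-\Div\big(b(\mu)\rho+\mu\,Db(\mu)\rho\big)$. By Assumption \ref{asp:b},
\begin{equation}\label{Lbounds}
\begin{gathered}
\B(\nu)-\B(\mu)=\int_0^1L_{\mu+\tau(\nu-\mu)}(\nu-\mu)\,\d\tau,\qquad
\|(L_\nu-L_\mu)\rho\|_{-s-1}\le C\|\nu-\mu\|\,\|\rho\|,\\
\|L_\mu\rho\|_{k-1}\le C\|\rho\|_k\quad\text{for }k\in\{-s-1,-s,-s+1\}.
\end{gathered}
\end{equation}
All our estimates on finite time intervals come from the linear equation
\begin{equation}\label{lin}
\d Z_r=\big(\A Z_r+K_rZ_r+f_r+\tilde f_r\big)\d r+\sum_j\big(S_jZ_r+g^j_r\big)\d W^j_r+\d M_r,\qquad t\le r\le u .
\end{equation}
Here the data are progressively measurable, the $K_r$ are linear operators, and $M$ is an It\^o integral against finitely many Brownian motions independent of $W$.

\begin{lemma}[Energy estimates]\label{lem:energy}
Let $k\in\Z$ and $u-t\le T$. Suppose that $\|K_r\rho\|_{k-1}\le C_0\|\rho\|_k$, and compute $[M]$ in $H^k$. If the right side of \textup{(i)} is finite, then \eqref{lin} has a unique solution in $L^2(\Omega\times[t,u];H^{k+1})$ with the given initial value $Z_t$, and its paths are continuous in $H^k$. With $C$ depending only on $k,T,C_0$ and the $\sigma_j$, the following hold.
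\begin{enumerate}[\rm(i)]
\item The quantity $\E\|Z_u\|_k^2+\E\int_t^u\|Z_r\|_{k+1}^2\d r$ is at most
\[
C\,\E\Big[\|Z_t\|_k^2+\int_t^u\Big(\|f_r\|_{k-1}^2+(u-t)\|\tilde f_r\|_k^2+\sum_j\|g^j_r\|_k^2\Big)\d r+[M]_u-[M]_t\Big].
\]
\item If $\tilde f=0$, $g=0$ and $\d[M]_r\le\eta\,\d r$ for a constant $\eta$, then
\[
\E\|Z_u\|_k^4\le C\Big(\E\|Z_t\|_k^4+\E\int_t^u\|f_r\|_{k-1}^4\d r+\eta^2\Big).
\]
\item If $f,\tilde f,g,M$ vanish and the bound on $K_r$ also holds with $k+1$ in place of $k$, then $\E\|Z_u\|_{k+1}^2\le C(u-t)^{-1}\E\|Z_t\|_k^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $(1-\Delta)^{k/2}S_j(1-\Delta)^{-k/2}-S_j$ has order zero, and $S_j+S_j^*=-\Div\sigma_j$ on $L^2$. Hence
\[
|\langle S_j\rho,\rho'\rangle_k+\langle\rho,S_j\rho'\rangle_k|\le C\|\rho\|_k\|\rho'\|_k .
\]
The choices $\rho'=\rho$ and $\rho'=S_j\rho$ give
\begin{equation}\label{coer}
|\langle\rho,S_j\rho\rangle_k|\le C\|\rho\|_k^2,\qquad
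2\langle\rho,(\A+K_r)\rho\rangle_k+\sum_j\|S_j\rho\|_k^2\le-\tfrac12\|\rho\|_{k+1}^2+C\|\rho\|_k^2 .
\end{equation}
Thus \eqref{lin} is coercive in the triple $H^{k+1}\subset H^k\subset H^{k-1}$. Existence, uniqueness, continuity and It\^o's formula for $\|Z\|_k^2$ follow from \cite[Theorems 4.2.4 and 4.2.5]{PR}.

In that formula, Young's inequality absorbs the terms $2\langle Z,f\rangle_k$ and $2\langle S_jZ,g^j\rangle_k$ into the negative term of \eqref{coer}. Also $2\langle Z,\tilde f\rangle_k\le(u-t)^{-1}\|Z\|_k^2+(u-t)\|\tilde f\|_k^2$. Gronwall's lemma gives (i). In case (ii), both parts of \eqref{coer} show that the drift of $\|Z\|_k^4$ is at most $C(\|Z\|_k^4+\|f\|_{k-1}^4+\eta^2)$; localize and apply Gronwall's lemma. In case (iii), $Z_r\in L^2(\Omega;H^{k+1})$ for almost every $r$. Restarting at such an $r$ gives $\E\|Z_u\|^2_{k+1}\le C\E\|Z_r\|_{k+1}^2$. Average over $r$ and use (i).
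\end{proof}

By \eqref{Lbounds} and this lemma, $\PP$-valued solutions of \eqref{spde} are pathwise unique. So $(\mu_t)$ is a Markov process, and so is a pair $(\mu_t,\nu_t)$ of solutions driven by the same $W$. We write
\[
P_t\Phi(\mu)=\E[\Phi(\mu_t)],
\]
and $P^N_t(x,\cdot)$ for the transition kernel of \eqref{part}. Finally we specify the smooth test functions.

\begin{definition}[$C^{1,1}(\PP)$]
A function $\Phi$ belongs to $C^{1,1}(\PP)$ if there is a Lipschitz map $D\Phi:\PP\to H_0^*$ with $\Phi(\nu)-\Phi(\mu)=\int_0^1D\Phi(\mu+\tau(\nu-\mu))(\nu-\mu)\,\d\tau$. The Lipschitz constant of $D\Phi$ is denoted by $[\Phi]_2$.
\end{definition}

For such functions $\sup_\mu\|D\Phi(\mu)\|_{H_0^*}=[\Phi]_1$. Indeed, smooth positive densities are dense in $\PP$, and they can be perturbed in every smooth direction of $H_0$.

\subsection{Main results}

\begin{theorem}[Ergodicity of the flow of conditional measures]\label{thm:erg}
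Under Assumptions \ref{asp:b} and \ref{asp:h}, there are $C,c>0$ such that the following hold.
\begin{enumerate}[\rm(i)]
\item For each $t>0$, $P_t$ is a compact operator on $\Lip(\PP)$.
\item For all $t\ge0$, and for $\Phi$ in $\Lip(\PP)$ and in $C^{1,1}(\PP)$ respectively,
\[
[P_t\Phi]_1\le Ce^{-ct}[\Phi]_1,\qquad [P_t\Phi]_2\le Ce^{-ct}\big([\Phi]_1+[\Phi]_2\big).
\]
\item There is a unique invariant probability measure $\Pi$ on $\PP$, and $\W(\Law(\mu_t),\Pi)\le Ce^{-ct}$ for every initial law $\mu$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Estimates uniform in time and in the number of particles]\label{thm:part}
Under the same assumptions, there are $C,c>0$ such that the following hold for all $N\ge1$, $t\ge0$ and $\mathbf X_0=x\in(\T^d)^N$.
\begin{enumerate}[\rm(i)]
\item With $[\Phi]_2=\infty$ if $\Phi\notin C^{1,1}(\PP)$,
\[
\big|\E\Phi(m(\mathbf X_t))-P_t\Phi(m(x))\big|\le C\min\Big\{\frac{[\Phi]_1}{\sqrt N},\ \frac{[\Phi]_1+[\Phi]_2}{N}\Big\}.
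\]
If instead the $X^i_0$ are independent with law $\mu$, the same bound holds with $P_t\Phi(\mu)$ in place of $P_t\Phi(m(x))$.
\item The system \eqref{part} has a unique invariant law $\Pi^N$, and
\[
\big\|P^N_t(x,\cdot)-\Pi^N\big\|_{\rm TV}\le C\sqrt N\,e^{-ct}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}\label{rmk:scope}
We comment on the scope of these statements.
\begin{itemize}
\item Some condition on the noise is necessary. Take $d=n=1$, a constant $\sigma_1$, and the Kuramoto drift $b(x,\mu)=\kappa\int\sin(y-x)\mu(\d y)$ with $\kappa>1$. Without common noise there is a non-uniform stationary density, and additive noise only rotates it. A uniformly random rotation of this density gives one invariant measure. The point mass at the uniform distribution gives another.
\item For independent initial positions the rate $1/N$ is optimal. This is seen at $t=0$ with $\Phi(\mu)=\langle\mu,\varphi\rangle^2$.
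\item The approximation in Theorem \ref{thm:part}(i) is in law. We do not claim that $m(\mathbf X_t)$ and $\mu_t$ stay close along a given path of $W$.
\item The constants come from a compactness argument. We obtain no explicit dependence on the intensity of the common noise.
\end{itemize}
\end{remark}

\section{Variations of the Common Noise and Couplings}\label{sec:tools}

\subsection{Why vary the common noise?}
Let $J_T\rho$ be the derivative of $\mu_T$ with respect to the initial law in the direction $\rho$. Then $DP_T\Phi(\mu)\rho=\E[D\Phi(\mu_T)J_T\rho]$. For a general interaction $J_T\rho$ need not decay, so this formula alone gives no contraction.

If $J_T\rho$ were also the derivative of $\mu_T$ along some variation of $W$, Gaussian integration by parts would remove the derivative from $\Phi$. With finitely many noises we cannot expect an exact identity of this kind, but an approximate one suffices. Since $\PP$ is compact and the idiosyncratic noise makes $\rho\mapsto J_T\rho$ compact, finitely many variations will serve for all $(\mu,\rho)$. No estimate on their size is then needed.

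The results of this section are proved in Section \ref{sec:proofs}.

\subsection{The linearized flow}
Fix $T>0$; in this subsection constants may depend on $T$. Let $\mathcal U$ be the space of bounded, measurable, deterministic functions $h:[0,T]\to\R^n$. Denote by $\mu^{\nu,h}$ the flow started from $\nu$ with $W$ replaced by $W+\int_0^\cdot h_r\d r$. It solves \eqref{spde} with the additional drift $\sum_jh^j_tS_j\mu_t^{\nu,h}$. For $\rho\in H_0$, let $Z=Z^\mu[\rho,h]$ solve
\begin{equation}\label{var}
\d Z_t=\Big(\A Z_t+L_{\mu_t}Z_t+\sum_jh^j_tS_j\mu_t\Big)\d t+\sum_jS_jZ_t\,\d W^j_t,\qquad Z_0=\rho .
\end{equation}
It takes values in $H_0$. Set $J^\mu_t\rho=Z_t^\mu[\rho,0]$ and $A^\mu h=Z_T^\mu[0,h]$.

\begin{lemma}\label{lem:var}
For $t\le T$ the following hold.
\begin{enumerate}[\rm(i)]
\item $\E\|\mu^{\nu,h}_t-\mu_t\|^4+\E\|\mu_t^{\nu,h}-\mu_t-Z_t^\mu[\nu-\mu,h]\|^2\le C(\|\nu-\mu\|+\|h\|_\infty)^4$.
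\item $\E\|Z^\nu_t[\rho,h]-Z^\mu_t[\rho,h]\|^2\le C\|\nu-\mu\|^2(\|\rho\|+\|h\|_\infty)^2$.
\item $\E\|J_t^\mu\rho\|^2\le C\|\rho\|^2$ and $\E\|J^\mu_T\rho\|^2\le C\|\rho\|_{-s-1}^2$.
\item If $\mathbf X_0=x$ and $\mu=m(x)$, then $\E\|m(\mathbf X_t)-\mu_t\|^4+\E\big\|\E[m(\mathbf X_t)|\G]-\mu_t\big\|^2\le CN^{-2}$.
\end{enumerate}
\end{lemma}

Let $\mathcal C$ be the algebra of random variables $F(W_{t_1},\dots,W_{t_k})$, where $t_i\le T$ and $F$ is smooth and bounded with bounded derivatives.

\begin{theorem}[H\"ormander theorem for flows of conditional measures]\label{thm:hor}
For every $\mu\in\PP$, the linear span of $\{F\,A^\mu h:F\in\mathcal C,\ h\in\mathcal U\}$ is dense in $L^2(\Omega,\G_T;H_0)$.
\end{theorem}

\subsection{Two couplings}
The first coupling brings any two flows together with positive probability.

\begin{proposition}\label{prop:meet}
For each $\eta>0$ there is $p>0$ such that any two solutions of \eqref{spde} driven by the same $W$ satisfy $\P(\|\mu_1-\nu_1\|\le\eta)\ge p$.
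\end{proposition}

The second acts at distances of order $N^{-1/2}$ and below, which the limit equation does not resolve. For $x,y\in(\T^d)^N$ define $r(x,y)\ge0$ by
\begin{equation}\label{rdef}
r(x,y)^2=N\|m(x)-m(y)\|^2+\frac1N\#\{i:x_i\ne y_i\}.
\end{equation}

\begin{proposition}\label{prop:passive}
Let $t\geq0$, $x,y\in(\T^d)^N$ and $r=r(x,y)$. There are a coupling $(x',y')$ of $P_t^N(x,\cdot)$ and $P_t^N(y,\cdot)$ and an event $G$ such that $r'=r(x',y')$ satisfies
\[
\E[r'^2\one_G]\le Ce^{-ct}r^2,\qquad \P(G^c)\le\min\big\{Cr,\ 1-\tfrac12e^{-Cr^2}\big\},\qquad \E r'\le C_t(1+r).
\]
Here $C$ and $c$ do not depend on $t$, and none of the constants depends on $N$.
\end{proposition}

\section{Proof of Main Results (Theorems \ref{thm:erg} and \ref{thm:part})}

We first turn Theorem \ref{thm:hor} into two smoothing inequalities. Together with Proposition \ref{prop:meet} they give the spectral gap, which in turn gives propagation of chaos uniformly in time. The last step combines this with Proposition \ref{prop:passive}.

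\subsection{Step 1: smoothing inequalities}

\begin{proposition}\label{prop:LY}
For all $T,\theta>0$ there is $C_\theta<\infty$ such that
\begin{align}
[P_T\Phi]_1&\le\theta[\Phi]_1+C_\theta\osc\Phi&&\text{for }\Phi\in\Lip(\PP),\label{LY1}\\
[P_T\Phi]_2&\le\theta[\Phi]_2+C_\theta[\Phi]_1&&\text{for }\Phi\in C^{1,1}(\PP).\label{LY2}
\end{align}
\end{proposition}

\begin{proof}
Let $\Phi\in C^{1,1}(\PP)$. By Lemma \ref{lem:var}(i)--(iii), $P_t\Phi\in C^{1,1}(\PP)$ with $DP_t\Phi(\mu)\rho=\E[D\Phi(\mu_t)J^\mu_t\rho]$, and
\begin{equation}\label{short}
[P_t\Phi]_1\le C[\Phi]_1,\qquad[P_t\Phi]_2\le C([\Phi]_1+[\Phi]_2),\qquad t\le T .
\end{equation}
By Lemma \ref{lem:var}(i), the first bound holds for all Lipschitz $\Phi$.

For $F\in\mathcal C$ and $h\in\mathcal U$, the Cameron--Martin theorem gives
\[
\E\big[F(W)\Phi(\mu_T^{\mu,\tau h})\big]=\E\Big[F\Big(W-\tau\int_0^\cdot h\,\d r\Big)\Phi(\mu_T)\,e^{\tau\int_0^Th\cdot\d W-\frac{\tau^2}2\int_0^T|h|^2\d r}\Big].
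\]
Differentiate at $\tau=0$, using Lemma \ref{lem:var}(i) on the left. With $\partial_hF$ the derivative of $F$ in the direction $\int_0^\cdot h\,\d r$, we get
\[
\E\big[D\Phi(\mu_T)\,FA^\mu h\big]=\E\Big[\Phi(\mu_T)\Big(F\int_0^Th\cdot\d W-\partial_hF\Big)\Big].
\]
For a finite family $\mathbf u=(F_l,h_l)_l$, put
\[
R^{\mathbf u}(\mu,\rho)=J_T^\mu\rho-\sum_lF_lA^\mu h_l,\qquad I^{\mathbf u}=\sum_l\Big(F_l\int_0^Th_l\cdot\d W-\partial_{h_l}F_l\Big).
\]
The variable $I^{\mathbf u}$ is centered and square integrable, and it does not depend on $(\mu,\rho)$. For all $\mu$ and $\rho$,
\begin{equation}\label{ibp}
DP_T\Phi(\mu)\rho=\E\big[D\Phi(\mu_T)R^{\mathbf u}(\mu,\rho)\big]+\E\big[\Phi(\mu_T)I^{\mathbf u}\big].
\end{equation}

Let $\mathbb B$ be the closed unit ball of $H_0$ with the topology of $H^{-s-1}$. Then $\PP\times\mathbb B$ is compact. By Lemma \ref{lem:var}(ii) and (iii), each $R^{\mathbf u}$ is continuous from $\PP\times\mathbb B$ to $L^2(\Omega;H)$. By Theorem \ref{thm:hor}, the open sets $\{\E\|R^{\mathbf u}\|^2<\theta^2\}$ cover $\PP\times\mathbb B$. Fix a finite subcover.

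Given $(\mu,\rho)\in\PP\times\mathbb B$, choose $\mathbf u$ from this subcover with $\E\|R^{\mathbf u}(\mu,\rho)\|^2<\theta^2$. Then \eqref{ibp} is at most $\theta[\Phi]_1+\E|I^{\mathbf u}|\osc\Phi$ in absolute value, which proves \eqref{LY1} for $\Phi\in C^{1,1}(\PP)$. Now use the same $\mathbf u$ at another point $\nu$:
\begin{align*}
DP_T\Phi(\nu)\rho-DP_T\Phi(\mu)\rho
={}&\E\big[(D\Phi(\nu_T)-D\Phi(\mu_T))R^{\mathbf u}(\mu,\rho)\big]\\
&+\E\big[D\Phi(\nu_T)(R^{\mathbf u}(\nu,\rho)-R^{\mathbf u}(\mu,\rho))\big]
+\E\big[(\Phi(\nu_T)-\Phi(\mu_T))I^{\mathbf u}\big].
\end{align*}
By Lemma \ref{lem:var}(i) and (ii), this is bounded by $(C\theta[\Phi]_2+C_\theta[\Phi]_1)\|\nu-\mu\|$, with $C$ independent of $\theta$. Renaming $\theta$ gives \eqref{LY2}.

Finally let $\Phi$ be Lipschitz. Extend it to $H$ with the same Lipschitz constant, infimum and supremum. Compose the extension with the projection onto finitely many Fourier modes, and mollify in those modes. This gives smooth cylindrical functions, with no larger Lipschitz constant or oscillation, which converge to $\Phi$ uniformly on $\PP$. Inequality \eqref{LY1} passes to the limit.
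\end{proof}

A bounded sequence in $\Lip(\PP)$ has a uniformly convergent subsequence. Apply \eqref{LY1} to the differences of its terms, with $\theta$ arbitrarily small. The images under $P_T$ are then seen to be Cauchy in $\Lip(\PP)$. This proves Theorem \ref{thm:erg}(i).

\subsection{Step 2: the spectral gap}
Take $T=1$ and $\theta=\frac12$, and let $C_*\geq1$ be the constant in Proposition \ref{prop:LY}. Apply Proposition \ref{prop:meet} with $\eta=1/(8C_*)$. The difference $|\Phi(\mu_1)-\Phi(\nu_1)|$ never exceeds $\osc\Phi$, and with probability at least $p$ it is at most $\eta[\Phi]_1$. Hence
\[
\osc P_1\Phi\le(1-p)\osc\Phi+p\eta[\Phi]_1 .
\]
Adding a multiple of \eqref{LY1} yields
\[
\osc P_1\Phi+\frac p{2C_*}[P_1\Phi]_1\le\Big(1-\frac p2\Big)\osc\Phi+\frac34\cdot\frac p{2C_*}[\Phi]_1 .
\]
Since $\osc\Phi\le C[\Phi]_1$, iteration and \eqref{short} give the first bound in Theorem \ref{thm:erg}(ii). Then \eqref{LY2} gives $[P_{k+1}\Phi]_2\le\frac12[P_k\Phi]_2+Ce^{-ck}[\Phi]_1$. With \eqref{short} and a smaller $c$, the second bound follows.

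By Kantorovich duality, for large $t_0$ the adjoint of $P_{t_0}$ is a strict contraction for the complete metric $\W$. It commutes with the whole semigroup, so its unique fixed point $\Pi$ is invariant. The same duality gives the rate in Theorem \ref{thm:erg}(iii).

\subsection{Step 3: propagation of chaos uniformly in time}\label{sec:tele}
Let $t\le1$, $\mu=m(x)$ and $\rho_t=m(\mathbf X_t)-\mu_t$. For Lipschitz $\Psi$, Lemma \ref{lem:var}(iv) gives
\[
|\E\Psi(m(\mathbf X_t))-P_t\Psi(m(x))|\le[\Psi]_1\,\E\|\rho_t\|\le C[\Psi]_1N^{-1/2}.
\]
For $\Psi\in C^{1,1}(\PP)$, expand at the $\G$-measurable point $\mu_t$. The same difference is then at most
\[
\big|\E\big[D\Psi(\mu_t)\E[\rho_t|\G]\big]\big|+\tfrac12[\Psi]_2\,\E\|\rho_t\|^2\le C([\Psi]_1+[\Psi]_2)N^{-1}.
\]
For general $t$, set $t_k=k\wedge t$ and $\Psi_k=P_{t-t_{k+1}}\Phi$. Then
\[
\E\Phi(m(\mathbf X_t))-P_t\Phi(m(x))=\sum_{0\le k<t}\E\Big[\Psi_k\big(m(\mathbf X_{t_{k+1}})\big)-P_{t_{k+1}-t_k}\Psi_k\big(m(\mathbf X_{t_k})\big)\Big].
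\]
Condition the $k$th term on $\mathbf X_{t_k}$ and use the two bounds above. By Theorem \ref{thm:erg}(ii), the resulting series is geometric. This proves Theorem \ref{thm:part}(i) for deterministic initial positions.

For independent initial positions with law $\mu$, we have $\E m(\mathbf X_0)=\mu$ and $\E\|m(\mathbf X_0)-\mu\|^2\le C/N$. Therefore
\[
|\E P_t\Phi(m(\mathbf X_0))-P_t\Phi(\mu)|\le C\min\big\{[P_t\Phi]_1N^{-1/2},\ [P_t\Phi]_2N^{-1}\big\},
\]
and Theorem \ref{thm:erg}(ii) completes the proof of (i).

\subsection{Final step: mixing of the particle system}
Write $r=r(x,y)$, and write $r'$ for the value of \eqref{rdef} under a coupling of $P_t^N(x,\cdot)$ and $P^N_t(y,\cdot)$. By Steps 2 and 3, the laws of the two empirical measures at time $t$ are at $\W$-distance at most $Ce^{-ct}\|m(x)-m(y)\|+CN^{-1/2}$. Disintegration lifts an optimal coupling of these laws to a coupling of the configurations.

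Combining this with Proposition \ref{prop:passive}, we find $C_1\ge1$ and $c>0$ such that for each $t$ two couplings are available:
\begin{enumerate}[(A)]
\item one with $\E r'\le C_1(e^{-ct}r+1)$;
\item one with $\E[r'^2\one_G]\le C_1^2e^{-2ct}r^2$, \ $\P(G^c)\le\min\{C_1r,1-\frac12e^{-C_1r^2}\}$ \ and \ $\E r'\le C_t(1+r)$.
\end{enumerate}
Put $\Lambda=4C_1$ and $p=\frac12e^{-C_1\Lambda^2}$. Fix $t$ so large that $\kappa=C_1e^{-ct}$ satisfies $\kappa\le\frac14$ and $(2\Lambda^2\kappa)^2\le p/2$. Then fix $\gamma>0$ with $\gamma C_t(1+\Lambda)\le p/4$. None of these numbers depends on $N$. Following \cite{HMS}, define
\[
a=1\wedge(\Lambda r),\qquad D=\sqrt{a\,(1+\gamma r)},
\]
and define $a',D'$ from $r'$ in the same way.

If $r\le1/\Lambda$, coupling (B) gives $\E a'\le\Lambda\kappa r+C_1r\le a/2$.

If $1/\Lambda<r\le\Lambda$, then $a=1$. Coupling (B) and Chebyshev's inequality give
\[
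\P\big(G\cap\{r'\le1/(2\Lambda)\}\big)\ge p-(2\Lambda^2\kappa)^2\ge p/2,
\]
so that $\E a'\le1-p/4$. In both of these cases, the Cauchy--Schwarz inequality yields
\[
(\E D')^2\le\E a'\,(1+\gamma\E r')\le(1-p/4)(1+p/4)\,a\le(1-p^2/16)D^2 .
\]

If $r>\Lambda$, then $a=1$ and coupling (A) gives $\E r'\le r/2$. Hence
\[
(\E D')^2\le1+\frac{\gamma r}2\le\frac{1+\gamma\Lambda/2}{1+\gamma\Lambda}\,D^2 .
\]

So there is $q<1$, independent of $N$, such that the optimal transport cost between $P^N_t(x,\cdot)$ and $P^N_t(y,\cdot)$, for the cost $D$, is at most $qD(x,y)$. The function $D$ is bounded and lower semicontinuous. By convexity of the optimal cost under mixtures \cite[Theorem 4.8]{Vi}, the cost at time $kt$ is at most $q^kD(x,y)$.

If $x\ne y$, then $N^{-1/2}\le r\le CN^{1/2}$. Thus $N^{-1/4}\one_{\{x\ne y\}}\le D(x,y)\le CN^{1/4}$, and
\[
\|P^N_{kt}(x,\cdot)-P^N_{kt}(y,\cdot)\|_{\rm TV}\le C\sqrt N\,q^k\qquad\text{for all }x,y .
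\]
An invariant law exists because \eqref{part} is a Feller process on a compact space. Integrate in $y$ against it, and recall that total variation distance does not increase with time. This proves Theorem \ref{thm:part}(ii), including uniqueness.\qed

\section{Proof of Results in Section \ref{sec:tools}}\label{sec:proofs}

Unless stated otherwise, Lemma \ref{lem:energy} is applied with $k=-s$, and the terms of \eqref{lin} that are not mentioned are zero.

\subsection{Proof of Lemma \ref{lem:var}}
The difference $V=\mu^{\nu,h}-\mu$ solves \eqref{lin} with $K_t=\int_0^1L_{\mu_t+\tau V_t}\d\tau$ and $f=\sum_jh^jS_j\mu^{\nu,h}$. Since $\|f\|_{-s-1}\le C\|h\|_\infty$, Lemma \ref{lem:energy}(ii) bounds the first term in (i). The process $V-Z^\mu[\nu-\mu,h]$ starts at zero and solves \eqref{lin} with $K_t=L_{\mu_t}$ and
\[
f_t=\B(\mu_t+V_t)-\B(\mu_t)-L_{\mu_t}V_t+\sum_jh^j_tS_jV_t .
\]
By \eqref{Lbounds}, $\|f_t\|_{-s-1}\le C(\|V_t\|^2+\|h\|_\infty\|V_t\|)$. Lemma \ref{lem:energy}(i) bounds the second term.

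The difference in (ii) starts at zero and solves \eqref{lin} with $K_t=L_{\mu_t}$ and $f_t=(L_{\nu_t}-L_{\mu_t})Z_t^\nu[\rho,h]$. Use \eqref{Lbounds}, the Cauchy--Schwarz inequality, and the fourth-moment bounds for $\nu_t-\mu_t$ and $Z^\nu_t[\rho,h]$. Statement (iii) follows from Lemma \ref{lem:energy}(i), and from Lemma \ref{lem:energy}(iii) with $k=-s-1$.

For (iv), let $V=m(\mathbf X)-\mu$. It solves \eqref{lin} with $K_t=\int_0^1L_{\mu_t+\tau V_t}\d\tau$ and $M=M^N$. By \eqref{MN} and Lemma \ref{lem:energy}(ii), $\E\|V_t\|^4\le CN^{-2}$. It also solves \eqref{lin} with $K_t=L_{\mu_t}$, $M=M^N$ and a source satisfying $\|f_t\|_{-s-1}\le C\|V_t\|^2$. Condition this second equation on $\G$. The operator $L_{\mu_t}$ is $\G$-measurable, and the term $M^N$ disappears. Hence $\E[V_t|\G]$ solves \eqref{lin} with the single source $\E[f_t|\G]$, and Lemma \ref{lem:energy}(i) concludes the proof.\qed

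\subsection{Proof of Theorem \ref{thm:hor}}
We begin with a positivity property.

\begin{lemma}\label{lem:supp}
Almost surely, $\mu_T$ has full support.
\end{lemma}

\begin{proof}
Let $O$ be an open ball with center $z$, and let $E=\{\mu_T(O)=0\}\in\G_T$. Then $\P(E\cap\{X_T\in O\})=0$. Let $\zeta\in[-\pi,\pi)^d$ satisfy $X_{T-\delta}+\zeta=z$ in $\T^d$. By Girsanov's theorem there is $\Q\sim\P$ under which $B$ acquires the drift $\delta^{-1}\zeta$ on $[T-\delta,T]$, while $W$ remains a Brownian motion. The coefficients of \eqref{mkv} are bounded, so $\E^\Q\,{\rm dist}(X_T,z)\le C\sqrt\delta$. Therefore
\[
\P(E)=\Q(E)\le\Q(X_T\notin O)\longrightarrow0\qquad\text{as }\delta\to0 .
\]
Let $O$ range over a countable base.
\end{proof}

Let $\M$ be the closure of the span in Theorem \ref{thm:hor}. Being a closed subspace, it is weakly closed. Every bounded $\G_T$-measurable variable is a bounded almost sure limit of elements of the algebra $\mathcal C$. Hence $\M$ is stable under multiplication by all such variables.

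For $U\in L^2(\Omega,\G_t;H)$, let $J_{t,u}U$ be the value at time $u$ of the solution of \eqref{var} with $h=0$, started from $U$ at time $t$. These operators are uniformly bounded on $L^2$. By uniqueness they satisfy $J_{t,T}=J_{u,T}J_{t,u}$, and $J_{t,u}(\zeta U)=\zeta J_{t,u}U$ whenever $\zeta$ is a $\G_t$-measurable scalar with $\zeta U\in L^2$. We use two continuity facts:
\begin{equation}\label{cont}
\E\|J_{t,u}U-U\|^2\le C(u-t)\,\E\|U\|^2_{-s+1},\qquad
\lim_{u\to t}\E\|\mu_u-\mu_t\|^2_{-s+1}=0 .
\end{equation}
The first is Lemma \ref{lem:energy}(i) with $f=(\A+L_{\mu_r})U$ and $g^j=S_jU$. The second follows from path continuity and compactness of $\PP$ in $H^{-s+1}$.

Define the linear space
\[
\mathfrak h=\big\{v\in C^\infty(\T^d;\R^d):\ J_{t,T}S_v\mu_t\in\M\text{ for all }t\in[0,T)\big\}.
\]
We show that $\mathfrak g\subset\mathfrak h$. Throughout, $K_r=L_{\mu_r}$, the time $t<T$ is fixed, and $\delta\downarrow0$.

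\smallskip\noindent\emph{The fields $\sigma_j$ belong to $\mathfrak h$.}
Take $h=\delta^{-1}\one_{[t,t+\delta]}e_j$ and $Z=Z^\mu[0,h]$. On $[t,t+\delta]$, the process $Z_r-\frac{r-t}\delta S_j\mu_t$ starts at zero and solves \eqref{lin} with
\[
f_r=\tfrac{r-t}\delta(\A+K_r)S_j\mu_t,\qquad \tilde f_r=\delta^{-1}S_j(\mu_r-\mu_t),\qquad g^l_r=\tfrac{r-t}\delta S_lS_j\mu_t .
\]
The terms $f$ and $g$ are bounded in $H$, and $\delta\,\E\int_t^{t+\delta}\|\tilde f_r\|^2\d r\to0$ by \eqref{cont}. Hence $Z_{t+\delta}\to S_j\mu_t$ in $L^2$. By \eqref{cont} again,
\[
A^\mu h-J_{t,T}S_j\mu_t=J_{t+\delta,T}\big(Z_{t+\delta}-J_{t,t+\delta}S_j\mu_t\big)\longrightarrow0\quad\text{in }L^2 .
\]
Thus $\sigma_j\in\mathfrak h$.

\smallskip\noindent\emph{If $v\in\mathfrak h$, then $[\sigma_j,v]\in\mathfrak h$.}
Put $V_r=S_v\mu_r-J_{t,r}S_v\mu_t$ for $r\ge t$. Since $v\in\mathfrak h$,
\begin{equation}\label{inM}
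J_{t+\delta,T}V_{t+\delta}=J_{t+\delta,T}S_v\mu_{t+\delta}-J_{t,T}S_v\mu_t\in\M .
\end{equation}
Let $U_l=S_{[\sigma_l,v]}\mu_t$ and $w_r=W_r-W_t$. Apply $S_v$ to \eqref{spde} and use $S_vS_l=S_lS_v+S_{[\sigma_l,v]}$. It follows that $V_r-\sum_lw^l_rU_l$ starts at zero and solves \eqref{lin} with
\begin{align*}
\tilde f_r&=S_v\big(\A\mu_r+\B(\mu_r)\big)-(\A+K_r)S_v\mu_r+\sum_lw_r^l(\A+K_r)U_l,\\
g^l_r&=S_{[\sigma_l,v]}(\mu_r-\mu_t)+\sum_kw^k_rS_lU_k .
\end{align*}
Because $\PP$ is bounded in $H^{-s+3}$, $\E\|\tilde f_r\|^2$ is bounded. By \eqref{cont}, $\E\|g^l_r\|^2\to0$ as $r\downarrow t$. Lemma \ref{lem:energy}(i) gives
\begin{equation}\label{expand}
\E\Big\|V_{t+\delta}-\sum_lw^l_{t+\delta}U_l\Big\|^2=o(\delta).
\end{equation}

Multiply \eqref{inM} by the bounded variable $\delta^{-1/2}\operatorname{sign}(w^j_{t+\delta})$, and set
\[
\zeta^l_\delta=\delta^{-1/2}\operatorname{sign}(w^j_{t+\delta})\,w^l_{t+\delta}.
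\]
By \eqref{expand}, the distance in $L^2$ from $\M$ to
\[
Y_\delta=J_{t+\delta,T}\Big(\sum_l\zeta^l_\delta U_l\Big)=\sum_l\zeta_\delta^l\,J_{t+\delta,T}U_l
\]
tends to zero. The first expression shows that $Y_\delta$ is bounded in $L^2$.

The variables $\zeta^l_\delta$ are bounded in $L^2$, have mean $\sqrt{2/\pi}\,\one_{\{l=j\}}$, and depend only on the increments of $W$ over $[t,t+\delta]$. By Blumenthal's zero--one law, each of their weak limit points is constant. So they converge weakly to their means. On the other hand, $J_{t+\delta,T}U_l\to J_{t,T}U_l$ strongly in $L^2$ by \eqref{cont}. Testing against bounded $H$-valued variables, we conclude that
\[
Y_\delta\rightharpoonup\sqrt{2/\pi}\,J_{t,T}U_j\quad\text{weakly in }L^2 .
\]
Since $\M$ is weakly closed, $J_{t,T}S_{[\sigma_j,v]}\mu_t\in\M$, as claimed.

\smallskip\noindent\emph{Conclusion.}
The iterated brackets $[\sigma_{j_1},[\sigma_{j_2},\dots,\sigma_{j_k}]]$ span $\mathfrak g$, so $\mathfrak g\subset\mathfrak h$. Letting $t\uparrow T$ and using \eqref{cont}, we get $S_v\mu_T\in\M$ for every $v\in\mathfrak g$.

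Suppose that $\varphi\in L^2(\Omega,\G_T;H^s)$ annihilates $\M$. Since $\M$ is stable under multiplication, almost surely
\[
\int_{\T^d}v\cdot\nabla\varphi\,\d\mu_T=0
\]
for each of the countably many iterated brackets $v$. On this event the identity extends to the uniform closure of $\mathfrak g$. By Assumption \ref{asp:h} and the inclusion $H^s\subset C^1$, that closure contains $\nabla\varphi$ itself. Hence $\int|\nabla\varphi|^2\d\mu_T=0$. By Lemma \ref{lem:supp}, $\varphi$ is almost surely constant in space, so it annihilates all of $L^2(\Omega,\G_T;H_0)$. Therefore $\M$ is the whole space.\qed

\subsection{Proof of Proposition \ref{prop:meet}}
Let $\Gamma$ be the group generated by the flows $e^{\tau\sigma_j}$, $\tau\in\R$. Let $\overline\Gamma$ be its uniform closure among continuous maps of $\T^d$; it is stable under composition. For smooth fields $v,w$, as $k\to\infty$, the maps
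\[
\big(e^{v/k}\circ e^{w/k}\big)^{k}\qquad\text{and}\qquad\big(e^{-w/k}\circ e^{-v/k}\circ e^{w/k}\circ e^{v/k}\big)^{k^2}
\]
converge uniformly to $e^{v+w}$ and $e^{[v,w]}$. These are the classical product and commutator formulas. Hence the flows of all elements of $\mathfrak g$ lie in $\overline\Gamma$. By Gronwall's lemma and Assumption \ref{asp:h}, so do the flows of all smooth gradient fields.

Fix a large integer $k$. For each of the $k$ points $z\in(2\pi/k)\Z/2\pi\Z$, let
\[
O_z=\{x\in\T^d:\ {\rm dist}(x_i,z+\pi)<\pi/k\text{ for some }i\}.
\]
The gradient flow of $\sum_i\cos(x_i-z)$ converges to $\bar z=(z,\dots,z)$ uniformly outside $O_z$. So some $\gamma_z\in\Gamma$ maps the complement of $O_z$ into the ball of radius $1/k$ around $\bar z$. This $\gamma_z$ is the time-one map of $\dot x=\sum_jh_z^j(t)\sigma_j(x)$ for a piecewise constant $h_z$. Each point of $\T^d$ lies in at most $d$ of the sets $O_z$. Given $\mu$ and $\nu$, we can therefore choose $z$ with $(\mu+\nu)(O_z)\le2d/k$.

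Let $h(t)=\delta^{-1}h_z(t/\delta)$ on $[0,\delta]$, where $\delta<1$, and replace $W$ by $W+\int_0^\cdot h\,\d r$ in \eqref{mkv}. Apart from the drift $\sum_jh^j\sigma_j$, all coefficients are bounded independently of $\delta$. Also $\int_0^\delta|h|\,\d t$ does not depend on $\delta$. Gronwall's lemma gives $\E\,{\rm dist}(X_\delta,\gamma_z(X_0))\le C_k\sqrt\delta$, and hence
\[
\E\|\mu_\delta^{\mu,h}-\delta_{\bar z}\|+\E\|\mu_\delta^{\nu,h}-\delta_{\bar z}\|\le C/k+C_k\sqrt\delta .
\]
Choose $k$ and then $\delta$, independently of $\mu$ and $\nu$, so that the right side is at most $\eta/2$. Then $\P(\|\mu_\delta^{\mu,h}-\mu_\delta^{\nu,h}\|\le\eta)\ge\frac12$. The Cameron--Martin theorem and the Cauchy--Schwarz inequality give
\[
\P(\|\mu_\delta-\nu_\delta\|\le\eta)\ge\frac14\min_z\exp\Big(-\frac1\delta\int_0^1|h_z|^2\d t\Big)=:p .
\]
This holds for all $\mu,\nu$. Apply the Markov property of the pair at time $1-\delta$.\qed

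\subsection{Proof of Proposition \ref{prop:passive}}
The idea is to let the second system move in the drift field generated by the first. The difference of the empirical measures then solves a linear equation, which is stable whatever the interaction. We first study particles in a given field,
\begin{equation}\label{tracer}
\d X_t=\beta_t(X_t)\,\d t+\d B_t+\sum_j\sigma_j(X_t)\circ\d W^j_t ,
\end{equation}
where $\beta$ is progressively measurable and $\|\beta_t\|_{s+1}\le\sup_\mu\|b(\mu)\|_{s+1}$. The constants in the next two lemmas do not depend on $\beta$.

\begin{lemma}\label{lem:refl}
Let $X$ solve \eqref{tracer} for $t\ge t_0$ in a filtration $(\F_t)$, and let $Y_{t_0}$ be $\F_{t_0}$-measurable. There is a solution $Y$ of \eqref{tracer} from $Y_{t_0}$, driven by $W$ and by $\widetilde B=\int O\,\d B$ for a predictable orthogonal matrix $O$, and there is a stopping time $\tau$, such that $Y=X$ and $O=I$ after $\tau$ and
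\[
\P(\tau>t\,|\,\F_{t_0})\le Ce^{-c(t-t_0)}\one_{\{X_{t_0}\ne Y_{t_0}\}} .
\]
\end{lemma}

\begin{proof}
Lift the two points to $\R^d$ at distance at most $\ell_0=\pi\sqrt d$. Let $\ell=|X-Y|$, and let $\tau$ be the first time $\ell=0$. Before $\tau$, take $O=I-2ee^\top$ with $e=(X-Y)/\ell$; the equation for $Y$ then has bounded, locally Lipschitz coefficients. Whenever $\ell$ reaches $\ell_0+1$, choose a new lift at distance at most $\ell_0$. These times do not accumulate, since the coefficients are bounded.

Between them, It\^o's formula and the Lipschitz continuity of the coefficients show that $\ell$ has drift at most some $C_0>0$, and that $\d[\ell]_t\ge4\,\d t$. So $1-e^{-C_0\ell}$ has drift at most $-c_0$ before $\tau$, where $c_0=C_0^2e^{-C_0(\ell_0+1)}$. It takes values in $[0,1]$ and can only jump downward. Hence $\E[(\tau-t)^+|\F_t]\le1/c_0$ for every $t\geq t_0$. Consequently $\P(\tau>t+2/c_0\,|\,\F_t)\le\frac12\one_{\{\tau>t\}}$, and iteration gives the claim.
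\end{proof}

\begin{lemma}\label{lem:decay}
Let $(\F_t)$ be the completed filtration of $(W,B^1,\dots,B^N)$, and let $\beta$ be progressively measurable for it. Suppose that $Z_t\in L^2(\Omega,\F_t;H_0)$ and that, for $u\ge t$,
\begin{equation}\label{fp}
\d Z_u=\big(\A Z_u-\Div(\beta_uZ_u)\big)\d u+\sum_jS_jZ_u\,\d W^j_u .
\end{equation}
Then $\E\|Z_u\|^2\le Ce^{-c(u-t)}\E\|Z_t\|^2$.
\end{lemma}

\begin{proof}
For $u\le t+1$ use Lemma \ref{lem:energy}(i). Next apply Lemma \ref{lem:energy}(iii) with $k=-s,\dots,-1$ on consecutive intervals of length $1/s$. This gives $\E\|Z_{t+1}\|_0^2\le C\E\|Z_t\|^2$. Since $Z_{t+1}$ has zero mass, we can write $Z_{t+1}=\alpha(\lambda-\lambda')$, where $\lambda,\lambda'\in\PP$ and $0\le\alpha\le C\|Z_{t+1}\|_0$ are $\F_{t+1}$-measurable.

Enlarge the space by an independent Brownian motion $B$ and independent uniform variables. At time $t+1$ start two particles with conditional laws $\lambda$ and $\lambda'$, and couple them by Lemma \ref{lem:refl}. Let $\lambda_u,\lambda'_u$ be their conditional laws given $\F_\infty$. Integrals against $B$ and $\widetilde B$ have zero conditional expectation. So, as in the derivation of \eqref{spde}, both $\lambda_u$ and $\lambda'_u$ solve \eqref{fp}. By uniqueness, $Z_u=\alpha(\lambda_u-\lambda'_u)$.

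Finally $\|\lambda_u-\lambda_u'\|\le C\,\P(\tau>u|\F_\infty)$. Therefore
\[
\E\|Z_u\|^2\le C\,\E[\alpha^2\one_{\{\tau>u\}}]\le Ce^{-c(u-t)}\E\alpha^2\le Ce^{-c(u-t)}\E\|Z_t\|^2.\qedhere
\]
\end{proof}

We now prove the proposition. Let $\mathbf X$ solve \eqref{part} from $x$, and set $\beta_u=b(m(\mathbf X_u))$. For each $i$, apply Lemma \ref{lem:refl} to $X^i$ and the initial point $y_i$, obtaining $Y^i$, $\widetilde B^i$ and $\tau_i$. By L\'evy's characterization, $W,\widetilde B^1,\dots,\widetilde B^N$ are independent Brownian motions. The number $n_u=\#\{i:\tau_i>u\}$ of uncoupled pairs satisfies
\[
\E n_u\le Ce^{-cu}n_0,\qquad n_0=\#\{i:x_i\ne y_i\}.
\]

The difference $\rho=m(\mathbf X)-m(\mathbf Y)$ solves \eqref{fp} with the extra term
\[
\d M_u=-\frac1N\sum_i\Div\big(\delta_{X^i_u}\d B^i_u-\delta_{Y^i_u}\d\widetilde B^i_u\big).
\]
The summands are orthogonal, and the $i$th one vanishes after $\tau_i$. Hence $\d[M]_u\le CN^{-2}n_u\,\d u$. Choose $T_0$ so that the factor in Lemma \ref{lem:decay} is at most $\frac14$ over a time $T_0$. On $[kT_0,(k+1)T_0]$, split $\rho$ into the solution of \eqref{fp} started from $\rho_{kT_0}$ and a part driven by $M$ from zero. Lemmas \ref{lem:decay} and \ref{lem:energy}(i) give
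\[
\E\|\rho_{(k+1)T_0}\|^2\le\tfrac12\E\|\rho_{kT_0}\|^2+CN^{-2}n_0e^{-ckT_0}.
\]
Iterate, and use Lemma \ref{lem:energy}(i) between the times $kT_0$. With the bound on $\E n_u$ and a smaller $c$, we obtain
\begin{equation}\label{rdecay}
\E\,r(\mathbf X_u,\mathbf Y_u)^2\le Ce^{-cu}r^2\qquad\text{for all }u\ge0 .
\end{equation}

It remains to correct the law of $\mathbf Y$. Put $\vartheta^i=b(Y^i,m(\mathbf X))-b(Y^i,m(\mathbf Y))$, so that $\sum_i|\vartheta^i|^2\le CN\|\rho\|^2$. Let $\Q$ be the Girsanov measure on $\F_t$ under which $W$ and the processes $\widetilde B^i+\int_0^\cdot\vartheta^i\d u$ are independent Brownian motions. Under $\Q$, the process $\mathbf Y$ solves \eqref{part} from $y$. By \eqref{rdecay}, the relative entropy of $\P$ with respect to $\Q$ is
\[
\mathcal H=\frac12\,\E\int_0^t\sum_i|\vartheta_u^i|^2\d u\le Cr^2,
\]
uniformly in $t$ and $N$. The inequalities of Pinsker and Bretagnolle--Huber \cite[Lemmas 2.5 and 2.6]{Ts} give
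\[
\|\P-\Q\|_{\rm TV}\le\min\big\{\sqrt{\mathcal H/2},\ 1-\tfrac12e^{-\mathcal H}\big\}.
\]

The path of $W$ on $[0,t]$ has the same law under $\P$ and $\Q$. Couple maximally the two conditional laws of $\mathbf Y_t$ given this path. On an extension of the space, this produces $y'$ such that $(W,y')$ has the $\Q$-law of $(W,\mathbf Y_t)$ and $\P(y'\ne\mathbf Y_t)\le\|\P-\Q\|_{\rm TV}$. Take $x'=\mathbf X_t$ and $G=\{y'=\mathbf Y_t\}$. The first two assertions follow from \eqref{rdecay} and the entropy bound.

For the third, let $\mu_t$ and $\nu_t$ be the flows driven by $W$ from $m(x)$ and $m(y)$. Each of $(W,x')$ and $(W,y')$ has the joint law of the common noise and a solution of \eqref{part} at time $t$. So Lemma \ref{lem:var}(i) and (iv) give
\[
\E r'\le1+\sqrt N\,\E\big[\|m(x')-\mu_t\|+\|\mu_t-\nu_t\|+\|\nu_t-m(y')\|\big]\le C_t(1+r).
\]
This completes the proof.\qed

\section{Application to long-run average rewards with partial observation}

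Consider the partially observed model of \cite[Section 6]{GZ}, on the torus and without jumps, over an infinite horizon. The controller sees only $W$ and uses a feedback $\alpha_t=\hat a(\mu_t)$ of the conditional law. The state follows
\[
\d X_t=\bar b(X_t,\alpha_t)\,\d t+\d B_t+\sum_j\sigma_j(X_t)\circ\d W^j_t .
\]
Assume that $\bar b$ and a running reward $f$ are smooth on $\T^d\times\R^q$, and that $\hat a(\mu)$ is a smooth function of finitely many integrals $\langle\mu,g_i\rangle$ with $g_i$ smooth. Then $b(x,\mu)=\bar b(x,\hat a(\mu))$ satisfies Assumption \ref{asp:b}.

Without common noise, a feedback may create several stable regimes, and its long-run reward may then depend on the initial law. Assumption \ref{asp:h} excludes this.

\begin{corollary}
Let $\Phi(\mu)=\langle\mu,f(\cdot,\hat a(\mu))\rangle$ and $\bar f=\int\Phi\,\d\Pi$.
\begin{enumerate}[\rm(i)]
\item There is $v\in\Lip(\PP)$ such that, for all $\mu\in\PP$ and $T\ge0$,
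\[
\Big|\E\int_0^Tf(X_t,\alpha_t)\,\d t-\bar f\,T-v(\mu)\Big|\le Ce^{-cT}.
\]
\item If $N$ agents are steered by $\hat a(m(\mathbf X_t))$, their long-run expected average reward per agent differs from $\bar f$ by at most $C/N$.
\item If $b'$ is any other drift satisfying Assumption \ref{asp:b}, with invariant measure $\Pi'$, then $\W(\Pi,\Pi')\le C\sup_{x,\mu}|b(x,\mu)-b'(x,\mu)|$, where $C$ does not depend on $b'$.
\end{enumerate}
\end{corollary}

\begin{proof}
The function $\Phi$ belongs to $C^{1,1}(\PP)$, and $\E f(X_t,\alpha_t)=P_t\Phi(\mu)$. By Theorem \ref{thm:erg}, the integral $v=\int_0^\infty(P_t\Phi-\bar f)\,\d t$ converges, is Lipschitz and satisfies (i). The average in (ii) is $\int\Phi(m(x))\,\Pi^N(\d x)$, so (ii) follows by letting $t\to\infty$ in Theorem \ref{thm:part}.

For (iii), start the flows $\mu_t$ and $\mu'_t$ of $b$ and $b'$ from the same law. Their difference solves \eqref{lin}, with $K_t$ built from $b$ as in the proof of Lemma \ref{lem:var} and with source $-\Div\big((b'(\mu'_t)-b(\mu'_t))\mu'_t\big)$. The norm of this source in $H^{-s-1}$ is at most $C\sup|b-b'|$. Hence $|P'_t\Psi-P_t\Psi|\le C[\Psi]_1\sup|b-b'|$ for $t\le1$. The telescoping argument of Section \ref{sec:tele} extends this bound to all $t$. Let $t\to\infty$.
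\end{proof}

The proof of (iii) uses only Assumptions \ref{asp:b} and \ref{asp:h}. So, along any uniformly continuous family of such interactions, the invariant measure is unique and varies continuously, including at parameters where the model without common noise has a discontinuous phase transition.

\end{document}
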